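\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
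\newcommand{\cV}{\mathcal V}
\newcommand{\sF}{\mathsf F}
\newcommand{\sg}{\mathsf g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fv}{\mathfrak v}
\newcommand{\eps}{\epsilon}
\allowdisplaybreaks[2]
\title{Optimal rate and expansion to all orders in the Tracy--Widom law for sample covariance matrices under quadratic form concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider the sample covariance matrix of $N$ independent vectors whose quadratic forms concentrate, with no independence between coordinates. At a regular right edge its largest eigenvalue is known to have a Tracy--Widom limit. We prove that its distribution function has an asymptotic expansion with error $O(N^{-D})$ for every $D$, uniformly on the real line. The terms are polynomial multiples of derivatives of the Tracy--Widom distribution function. No smoothness or Cram\'er condition is imposed on the data. After an explicit shift of the edge by $O(1/N)$, the Kolmogorov distance to the limit is $O(N^{-2/3})$. We compute the term of this order and deduce that, in general, no centering and scaling does better.
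\end{abstract}

\section{Introduction}

\subsection{Background and matrix model.}
Let $u_1,\ldots,u_N\in\R^M$ be independent isotropic vectors and let $\Sigma$ be a deterministic positive semidefinite matrix. We study the largest eigenvalue $\lambda_1(H)$ of
\begin{equation}
H=\frac1N\sum_{i=1}^Nq_iq_i^T,\qquad q_i=\Sigma^{1/2}u_i,
\end{equation}
when $M$ is comparable to $N$. If the coordinates of $u_i$ are independent, the limit law of $\lambda_1(H)$ is the Tracy--Widom distribution $F_1$ \cite{Joh,PY,LS,KY}. Bao and Xu \cite{BX} obtained this limit for unconditional log-concave vectors. Building on the local laws of \cite{FMPW,MM}, Chen and Lyu \cite{CL} showed that concentration of quadratic forms suffices. Ma, Fan and Misiakiewicz \cite{MFM} proved joint convergence at every regular edge, and Ma, Yu and Zhou \cite{MYZ} allowed larger fluctuations of the norms $|q_i|$. These theorems assert convergence without a rate. The simulations in \cite[Section~2.3]{MFM} show deviations from $F_1$ that decay slowly and depend on the model, and that paper leaves finite-sample corrections to future work.

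Rates are known in special cases. For white Wishart matrices, a careful centering gives the rate $N^{-2/3}$ \cite{EK,Ma}, and Bornemann \cite{Bor} found expansions whose terms are polynomial multiples of derivatives of the limit law. For general independent entries and $\Sigma=I$, Schnelli and Xu \cite{SX} proved the rate $N^{-1/3+\eps}$, improving on Wang \cite{Wang}.

We show that the rate $N^{-2/3}$, and an expansion of Bornemann's shape to all orders, hold under the hypotheses of \cite{CL} and without their restrictions $\Sigma\ge\tau I$ and $\lim M/N\neq1$.

\subsection{Main results.}
Fix $\tau>0$.

\begin{assumption}\label{ass:u}
\begin{enumerate}
\item[(i)] The vectors $u_i$ are independent and $\E u_iu_i^T=I_M$. Their laws may differ.
\item[(ii)] $\tau\le M/N\le\tau^{-1}$.
\item[(iii)] For each $p\ge2$ there is a constant $C_p$ such that $\|u_i^TAu_i-\Tr A\|_p\le C_p\|A\|_\HS$ for all $i$, $N$ and all deterministic $A$.
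\end{enumerate}
\end{assumption}

Let $\sigma_1\ge\cdots\ge\sigma_M\ge0$ be the eigenvalues of $\Sigma$. The function
\[
f(m)=-\frac1m+\frac1N\sum_{\alpha}\frac{\sigma_\alpha}{1+\sigma_\alpha m}
\]
has exactly one critical point $m_+$ in $(-\sigma_1^{-1},0)$. Put $\lambda_+=f(m_+)$ and $\gamma_+=(2/f''(m_+))^{1/3}$.

\begin{assumption}\label{ass:S}
$\tau\le\sigma_1\le\tau^{-1}$ and $1+\sigma_1m_+\ge\tau$.
\end{assumption}

The population enters the expansion through
\[
P=-m_+\Sigma(I+m_+\Sigma)^{-1},\qquad Q=P+P^2,\qquad c_j=\frac1N\Tr(P^j+P^{j+1}),\qquad \chi_j=\frac{c_j}{c_2}.
\]
One has $\Tr P^2=N$ and $\gamma_+=|m_+|c_2^{-1/3}$. Set $h=(Nc_2)^{-1/3}$ and
\begin{equation}\label{eq:ab}
\fm_0=-\frac{1+\chi_3}2,\qquad
\fa=\frac{4\chi_4+6\chi_3-5\chi_3^2-1}{20},\qquad
\fb=\frac{5\chi_3^2-2\chi_3-8\chi_4-3}{20}.
\end{equation}
The first corrections depend on the columns through the averaged tensor
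\[
\cK_{abcd}=\frac1N\sum_{i=1}^N\E[u_{ia}u_{ib}u_{ic}u_{id}]-\delta_{ab}\delta_{cd}-\delta_{ac}\delta_{bd}-\delta_{ad}\delta_{bc}.
\]
Write $\cK[A,B]=\sum\cK_{abcd}A_{ab}B_{cd}$ and define
\begin{equation}\label{eq:mv}
\begin{aligned}
\fm&=N^{-1}\cK[P,Q]+N^{-2}\langle\cK,(P\otimes P\otimes P\otimes Q)\cK\rangle,\\
\fv&=N^{-1}\cK[Q,Q]+2N^{-2}\langle\cK,(P\otimes P\otimes Q\otimes Q)\cK\rangle .
\end{aligned}
\end{equation}
The numbers in \eqref{eq:ab} and \eqref{eq:mv} are $O(1)$. Finally, let
\[
\widehat\lambda=\gamma_+N^{2/3}\Bigl(\lambda_1(H)-\lambda_+-\frac{\fm_0+\fm}{N|m_+|}\Bigr).
\]

\begin{theorem}[Expansion to all orders]\label{thm:main}
Under Assumptions~\ref{ass:u} and~\ref{ass:S}, for every $D>0$ there are polynomials $\mathfrak p_1,\ldots,\mathfrak p_{n_D}$ such that, uniformly in $s\in\R$,
\begin{equation}\label{eq:main}
\begin{aligned}
\Prob(\widehat\lambda\le s)=F_1(s)&+h^2\Bigl\{-\fa s^2F_1'(s)+\Bigl(\fb+\frac\fv2\Bigr)F_1''(s)\Bigr\}\\
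&+N^{-5/6}\sum_{j=1}^{n_D}\mathfrak p_j(s)F_1^{(j)}(s)+O(N^{-D}).
\end{aligned}
\end{equation}
The polynomials are determined by $D$, $N$, $\Sigma$ and the moments of the $u_i$ of order at most $n_D$. The number $n_D$, their degrees and coefficients, and the implied constant are bounded in terms of $D$, $\tau$ and $(C_p)$.
\end{theorem}

The columns may be discrete. For example, the theorem covers matrices of random signs.

\begin{corollary}[Optimal rate]\label{cor:main}
Under the same assumptions,
\begin{align*}
\sup_s|\Prob(\widehat\lambda\le s)-F_1(s)|&\le CN^{-2/3},\\
\inf_{a>0,\,b\in\R}\ \sup_s|\Prob(\lambda_1(H)\le as+b)-F_1(s)|&\ge c\bigl(|\fa|+|\fb+\fv/2|\bigr)N^{-2/3}-CN^{-5/6}.
\end{align*}
The Kolmogorov distance of $\gamma_+N^{2/3}(\lambda_1(H)-\lambda_+)$ to $F_1$ is $h|\fm_0+\fm|\sup F_1'+O(N^{-2/3})$.
\end{corollary}

\begin{remark}\label{rem:white}
Let $\Sigma=I$ and let the columns be identically distributed. With $\chi=\sqrt{N/M}$ we have $P=\chi I$, $\chi_3=\chi$ and $\chi_4=\chi^2$. The variable $\widehat\lambda$ centers $N\lambda_1(H)$ at
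\[
(\sqrt M+\sqrt N)^2\Bigl\{1+\frac1{\sqrt{MN}}\Bigl(\frac{\operatorname{Var}|u_1|^2}{M}+\frac{\|\cK\|_\HS^2}{M^2}-\frac52\Bigr)\Bigr\}
\]
and divides by $(\sqrt M+\sqrt N)(M^{-1/2}+N^{-1/2})^{1/3}$. Since $\fa=(6\chi-\chi^2-1)/20$, the rate $N^{-2/3}$ is optimal for every column law when $\chi$ stays away from $3\pm2\sqrt2$. For Gaussian columns we recover, to the relevant order, the centering of \cite{Ma} and the first correction of \cite{Bor}.
\end{remark}

\begin{remark}
The terms of \eqref{eq:mv} that are quadratic in $\cK$ are $O(1/N)$ for independent coordinates. We do not know whether they can be of order one under Assumption~\ref{ass:u}. We treat only the largest eigenvalue, so the joint laws and inner edges of \cite{MFM} are not covered, nor are the fluctuating norms of \cite{MYZ}.
\end{remark}

\subsection{Proof strategy.}
Give each column its true law with probability $\theta$ and the Gaussian law otherwise. We expand $\Prob(\lambda_1\le E)$ in $\theta$ around $0$. The $k$th derivative involves $k$ distinguished columns. Three ingredients are needed.

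The first is a bound for polynomials in resolvent forms of these columns, which we encode by diagrams. We iterate the self-consistent equation used in \cite{CL}, and we use their estimate of fourth cumulants by Schatten $3/2$-norms. Iterated expansions and tensor networks also appear in \cite{SX} and \cite{FMPW}, respectively. Here the point is that a large connected diagram gains a power of $N$ proportional to its number of vertices.

The second replaces the indicator of $\{\lambda_1\le E\}$ by a smooth function at a cost $N^{-D}$. The event is determined by a compression of a resolvent to $N^{4\eps}$ dimensions, and we show that the characteristic function of this compression is negligible at all large polynomial frequencies. We use decoupling and hypercontractivity, as in the local limit theorems of \cite{Ber,SS}, and a resolvent martingale in the spirit of \cite{vSW}.

These two steps make the Taylor remainder negligible. The Taylor coefficients involve finite-rank perturbations of a Wishart matrix, which we analyze through Muirhead's differential equations \cite{Mui}.

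\subsection{Notations and conventions.}
We write $|\cdot|$, $\|\cdot\|_\op$, $\|\cdot\|_\HS$ and $\|\cdot\|_p$ for the Euclidean, operator, Hilbert--Schmidt and $L^p$ norms. Scalars are identified with multiples of $I$, and inequalities between symmetric matrices refer to the semidefinite order. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} if its complement has negligible probability. The relation $X\prec Y$ means that $|X|\le N^aY$ with overwhelming probability for each $a>0$, uniformly in all parameters. The relation $X\lesssim Y$ means $X\le CY$.

\subsection{Organization.}
Section~\ref{sec:prelim} collects the inputs and introduces diagrams. Section~\ref{sec:proof} derives the main results from three propositions, which are proved in Sections~\ref{sec:diag}--\ref{sec:gauss}. Two short computations are given in the appendices.

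\section{Preliminaries}\label{sec:prelim}

\subsection{Settings.}
Multiplying the columns by independent signs changes neither $H$ nor $\cK$, so we assume that their laws are symmetric. We call a law \emph{admissible} if it is the law of $N^{-1/2}\Sigma^{1/2}u$, where $u$ is symmetric, isotropic and satisfies Assumption~\ref{ass:u}(iii). Let $\mu_\ell$ be the law of $x_\ell=N^{-1/2}q_\ell$, and put
\[
\mu_0=N(0,\Sigma/N),\qquad\Delta_\ell=\mu_\ell-\mu_0.
\]
Mixtures of admissible laws are admissible. Independent admissible vectors $x,x'$ satisfy
\begin{equation}\label{eq:ld}
\|x^TAx-N^{-1}\Tr\Sigma A\|_p+\|x^TAx'\|_p\lesssim N^{-1}\|A\|_\HS,\qquad \||Ax|\|_p\lesssim N^{-1/2}\|A\|_\HS.
\end{equation}
The last two bounds follow from the first one for matrices of rank one. The fourth cumulant tensor $\cK_x$ of $\sqrt Nx$ obeys $|\cK_x[A,B]|\lesssim\|A\|_\HS\|B\|_\HS$. Its contractions with a matrix and with a vector therefore satisfy
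\begin{equation}\label{eq:K}
\|\cK_x[A,\cdot,\cdot]\|_\HS\lesssim\|A\|_\HS,\qquad\|\cK_x[v,\cdot,\cdot,\cdot]\|_\HS\lesssim\sqrt N|v|.
\end{equation}
In particular $\|\cK_x\|_\HS\lesssim N$. The same bounds hold for $\cK$, so $\fm,\fv=O(1)$.

Replacing $\Sigma$ by $\Sigma+N^{-D_0}$ changes $\lambda_1(H)$ and the explicit constants of Section~1 by $O_\prec(N^{-D_0})$. We may thus assume $\Sigma\ge N^{-D_0}$, where $D_0$ is large depending on $D$.

Since $\Tr P^2=N$ and $\|P\|_\op\le\tau^{-1}$, we have $|m_+|\asymp1$, and a positive fraction of the $\sigma_\alpha$ is bounded below. The function $f$ is analytic and bounded in a fixed disc around $m_+$, with $f''(m_+)\asymp1$. Hence $f(m)=E$ has a nonreal root for $\lambda_+-c<E<\lambda_+$, and $\lambda_+$ is a regular edge in the sense of \cite{KY,FMPW}. Put
\[
d=-\frac1{\lambda_+m_+}\asymp1,\qquad\Pi=(\Sigma/d-\lambda_+)^{-1}.
\]
Then $-C\le\Pi\le-c$ and $d=1+N^{-1}\Tr\Sigma\Pi$.

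\subsection{Local law and rigidity.}
From now on, a bounded number of columns may have been removed from $H$. Let $\eta=N^{-2/3}$ and $z=\lambda_++\ii\eta$. Write
\[
R(w)=(H-w)^{-1},\quad B(w)=R(w)-\Pi,\quad R=R(z),\quad J=\eta R\bar R=\frac{B(z)-B(\bar z)}{2\ii}.
\]
We use the following cases of the anisotropic local law \cite[Theorem~2.4]{MM} and of rigidity \cite[Corollary~2.7]{FMPW}. The deterministic equivalent of $R$ in \cite{MM} differs from $\Pi$ by $O(N^{-1/3})$.

\begin{theorem}\label{thm:ll}
For deterministic unit vectors $a,b$, we have $a^TB(z)b\prec N^{-1/3}$. For $j\le cN$, we have $\lambda_j(H)-\gamma_j\prec N^{-2/3}j^{-1/3}$, where $\gamma_j$ is deterministic and $\lambda_+-\gamma_j\asymp(j/N)^{2/3}$.
\end{theorem}

Summing over a basis and over the eigenvalues gives, for deterministic $A$ with $\|A\|_\op\lesssim1$,
\begin{equation}\label{eq:B}
N^{-1}\Tr AB(z)\prec N^{-1/3},\qquad\Tr|B(z)|^{3/2}\prec N,\qquad\|B(z)\|_\HS\prec N^{2/3}.
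\end{equation}

\subsection{Deformed resolvents and diagrams.}
For small $\eps>0$, let
\begin{equation}\label{eq:window}
|E-\lambda_+|\lesssim N^{-2/3+\eps},\qquad\kappa=N^{-2/3+2\eps},\qquad K=\lceil N^{4\eps}\rceil.
\end{equation}
We consider deterministic symmetric perturbations $\cV$ such that
\begin{equation}\label{eq:V}
\operatorname{rank}\cV\le C,\qquad\Pi^{-1}+\cV\le-c.
\end{equation}
The next lemma is proved in Appendix~\ref{app:def}.

\begin{lemma}\label{lem:def}
Let $U$ be a random real $M\times K$ matrix with columns $U_i$ and $\|U\|_\op\le1$. Suppose that $G=(H-E-\kappa UU^T)^{-1}$ satisfies $\|G\|_\HS\prec N^{2/3}$.
\begin{enumerate}
\item[(a)] There are matrices $\Xi,\Xi_{ij}$ with Hilbert--Schmidt norms $O_\prec(N^{C\eps}\eta)$ such that
\[
G-\Pi=B(z)+\eta^{-1}(E-z)J+R\,\Xi R,\qquad\kappa GU_iU_j^TG=R\,\Xi_{ij}R.
\]
\item[(b)] For deterministic unit vectors, $a^T(G-\Pi)b\prec N^{-1/3+C\eps}$ and $|Ga|\prec N^{1/6+C\eps}$.
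\item[(c)] Under \eqref{eq:V}, $G_\cV=(G^{-1}+\cV)^{-1}$ differs from $G$ by $O_\prec(N^{1/3+C\eps})$ in trace norm. With overwhelming probability, $G<0$ implies $G_\cV<0$.
\end{enumerate}
\end{lemma}

A \emph{diagram} $\Gamma$ is a multigraph of bounded size, with loops allowed. Each vertex $a$ carries a variable $x_a\in\R^M$ and an admissible law $\mu_a$. It is either \emph{active}, and then integrated against $N(\mu_a-\mu_0)$, or \emph{passive}, and then integrated against $\mu_a$. An edge $e=ab$ carries one of the factors
\[
\begin{array}{ll}
\text{rigid:}&x_a^TAx_b-\delta_{ab}N^{-1}\Tr\Sigma A,\\[2pt]
\text{soft:}&x_a^TAB(z_e)A'x_b,\quad z_e\in\{z,\bar z\},\\[2pt]
\text{open:}&x_a^TR\,\Xi_eRx_b,\quad\|\Xi_e\|_\HS\le\eta.
\end{array}
\]
Here $A,A'$ are deterministic, have bounded operator norm and may depend on $e$. The \emph{value} $\val\Gamma$ is the integral of the product of these factors. It is a function of $H$. Admissible laws are symmetric and have the same covariance, so the value vanishes unless every active vertex has even degree at least four.

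\begin{proposition}\label{prop:diag}
Let $\Gamma$ have $v$ vertices, all active.
\begin{enumerate}
\item[(a)] If all edges are rigid, then $\val\Gamma=O(1)$. Moreover, $\val\Gamma=O(N^{-1/2})$ unless each component consists of one vertex with two loops, or of two vertices and four parallel edges.
\item[(b)] If $\Gamma$ has $m$ open edges, then $\sup_{(\Xi_e)}|\val\Gamma|\prec N^{-m/3}$. If every component contains an open edge, then also $\sup_{(\Xi_e)}|\val\Gamma|\prec N^{-v/126}$.
\end{enumerate}
\end{proposition}

The proof is postponed to Section~\ref{sec:diag}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Reduction to boundedly many non-Gaussian columns.}
The following proposition is proved in Section~\ref{sec:smooth}.

\begin{proposition}[Smoothing]\label{prop:smooth}
Fix $D>0$ and $0<\delta\le1/20$, let $\eps$ be sufficiently small, and assume \eqref{eq:window}. There is a matrix $U$ as in Lemma~\ref{lem:def}, determined by the columns of $H$, and a function $\varphi$ on symmetric $K\times K$ matrices whose derivatives of order $j\ge0$ are $O(N^{4\delta j})$, such that
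\[
\Prob(H+\cV\le E)=\E\varphi(\kappa U^TG_\cV U)+O(N^{-D})
\]
for all $\cV$ satisfying \eqref{eq:V}.
\end{proposition}

Let $\cP(\theta)$ be the probability of $\{\lambda_1(H)\le E\}$ when column $\ell$ has law $\mu_0+\theta\Delta_\ell$. Then
\begin{equation}\label{eq:der}
\cP^{(k)}(\theta)=\sum_{\ell_1,\ldots,\ell_k\ \mathrm{distinct}}\int\Prob_\theta\bigl(H^{(\ell_1,\ldots,\ell_k)}+XX^T\le E\bigr)\prod_{a=1}^k\Delta_{\ell_a}(\dd x_a),
\end{equation}
where $X=(x_1,\ldots,x_k)$ and the superscript lists the removed columns.

\begin{lemma}\label{lem:rem}
For fixed $k$, small $\eps$ and $E$ as in \eqref{eq:window}, $\sup_{0\le\theta\le1}|\cP^{(k)}(\theta)|\lesssim N^{1-k/126}$.
\end{lemma}

\begin{proof}
Outside a set of negligible measure, $I+X^T\Pi X=d+o(1)$. The Woodbury formula then shows that $\cV=XX^T$ satisfies \eqref{eq:V}. Apply Proposition~\ref{prop:smooth} to the minor, with $D=2k$. The argument of $\varphi$ is
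\[
\kappa U^TGU-\kappa U^TGX(d+Z)^{-1}X^TGU,
\]
where
\[
Z_{ab}=x_a^T(G-\Pi)x_b+\bigl(x_a^T\Pi x_b-\delta_{ab}N^{-1}\Tr\Sigma\Pi\bigr).
\]
The entries of $Z$ and of the second term are $O_\prec(N^{-1/3+C\eps})$. Expand $\varphi$ around $\kappa U^TGU$, and $(d+Z)^{-1}$ in powers of $Z$, to order $8k$. For small $\delta,\eps$ the remainder is $O(N^{-2k})$, so it contributes $O(N^{-k})$ to \eqref{eq:der}.

By Lemma~\ref{lem:def}(a), each entry of $\kappa U^TGXZ^iX^TGU$ is a sum over closed walks on $\{1,\ldots,k\}$ that contain an open edge. Hence \eqref{eq:der} is the expectation of a combination of diagrams with $k$ active vertices. Those with an isolated vertex vanish. In the others every component contains an open edge. For small $\delta,\eps$ the coefficients have total size at most $N^{1/2}$, including the factors needed to make $\|\Xi_e\|_\HS\le\eta$. Proposition~\ref{prop:diag}(b) completes the proof.
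\end{proof}

Taking $k\ge126(D+1)$, we obtain
\begin{equation}\label{eq:taylor}
\Prob(\lambda_1(H)\le E)=\sum_{j<k}\frac{\cP^{(j)}(0)}{j!}+O(N^{-D}).
\end{equation}

\subsection{Expansion of the Gaussian ensemble.}
Rescale $\Sigma$ so that $m_+=-1$. Then $\Sigma^{-1}=I+P^{-1}$ and $\lambda_+=1+N^{-1}\Tr P$. Let $y_\ell$ be independent $N(0,I/N)$ vectors. For $0\le N-n\le C$ and $P'>0$, define
\[
V_n(P')=\Prob\Bigl(\sum_{\ell\le n}y_\ell y_\ell^T\le E(I+P'^{-1})\Bigr),\qquad E=\lambda_++\frac uN,\qquad u=\frac sh+\fm_0,
\]
and put $\sF_n(s)=V_n(P)$. We work on $|s|\le N^{1/10}$.

The letter $\cD$ denotes an operator $\sum_{j\ge1}\mathfrak p_j(s)\partial_s^j$ of bounded order, whose polynomials have bounded degrees and coefficients. It may change from line to line. We write $X\simeq Y$ if, for any given $D$, the orders of truncation and the operators $\cD$ can be chosen so that $X-Y=O(N^{-D})$. All functions below have derivatives bounded by fixed powers of $N$, so such relations may be differentiated, by the Landau--Kolmogorov inequality. Put
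\[
\partial=-h\partial_s,\qquad\cA=h^2(-\fa s^2\partial_s+\fb\partial_s^2).
\]

\begin{proposition}\label{prop:gauss}
We have $\cD\sF_n\prec1$ for every $\cD$, and the following hold.
\begin{enumerate}
\item[(a)] If $P'\ge P$, $\Tr(P'-P)\le C$ and $t_m=\Tr P'^m-\Tr P^m$, then
\[
V_n(P')\simeq\bigl(1+t_1\partial+\tfrac12t_1^2\partial^2+N^{-1}\cD_t\bigr)\sF_n,
\]
where $\cD_t$ is a polynomial in finitely many $t_m$ with coefficients of type $\cD$.
\item[(b)] $\sF_N\simeq(1+\cA+N^{-1}\cD)F_1$.
\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{sec:gauss}.

\subsection{Evaluation of the Taylor coefficients.}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider \eqref{eq:der} at $\theta=0$ with $j$ columns $X=\Sigma^{1/2}Y$. Put
\[
Z_m=Y^TP^mY-N^{-1}\Tr P^m,\qquad e=1+u/N.
\]
The entries of $Z_m$ are rigid edges for the covariance $I$, and they are $O_\prec(N^{-1/2})$. Outside a set of negligible measure, the probability in \eqref{eq:der} equals $V_{N-j}(P')$ with
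\[
P'=(P^{-1}-YY^T/E)^{-1}=P+PY(e-Z_1)^{-1}Y^TP.
\]
Each $t_m$ can be expanded to any order in $u/N$ and the entries of the matrices $Z_i$. In particular, $t_1=\Tr[(e-Z_1)^{-1}(I+Z_2)]$. At $e=1$ this equals $j+\xi$, where
\[
\xi=\sum_{i\ge0}\Tr\bigl[Z_1^i(Z_1+Z_2)\bigr].
\]
Since $hu/N=N^{-1}(s+h\fm_0)$, the terms containing $u/N$ can be absorbed into $N^{-1}\cD$.

First integrate Proposition~\ref{prop:gauss}(a) over Gaussian $Y$. As $\E\xi$ and $\E\xi^2$ are $O(1/N)$, we get
\[
\sF_N\simeq(1+j\partial+\tfrac12j^2\partial^2+N^{-1}\cD)\sF_{N-j}.
\]
Inverting by a finite Neumann series gives
\[
V_{N-j}(P')\simeq\bigl(1+\xi\partial+\tfrac12\xi^2\partial^2+N^{-1}\cD_Z\bigr)\sF_N,
\]
where $\cD_Z$ is a polynomial in the rigid edges.

Now insert this into \eqref{eq:der} and \eqref{eq:taylor}, and use Proposition~\ref{prop:diag}(a). The last term gives $N^{-1}\cD\sF_N$. Up to $O(N^{-1/2})$, only two terms of $\xi$ survive:
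\[
(y_1^TPy_1)(y_1^TQy_1)\ \text{ for }j=1,\qquad 2(y_1^TPy_2)^3(y_1^TQy_2)\ \text{ for }j=2.
\]
Here $y_a$ are the columns of $Y$. With the weights $1/j!$ these terms sum to $\fm+O(1/N)$. The terms of $\xi^2$ are pairs of closed walks. Disjoint pairs give $\fm^2$. The surviving intersecting pairs are $(y_1^TQy_1)^2$ and $4(y_1^TPy_2)^2(y_1^TQy_2)^2$, and they give $\fv$. Both statements hold up to $O(N^{-1/2})$. By Proposition~\ref{prop:gauss}(b),
\[
\Prob(\lambda_1(H)\le E)=\Bigl(1+\fm\partial+\tfrac12(\fm^2+\fv)\partial^2+\cA+N^{-5/6}\cD\Bigr)F_1(s)+O(N^{-D}).
\]
Replace $s$ by $s+h\fm$ and apply Taylor's formula. This proves \eqref{eq:main} for $|s|\le N^{\eps}$. For larger $|s|$, both sides differ negligibly from $\mathbf 1(s>0)$, by rigidity and the exponential decay of all derivatives of $F_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first and last assertions follow from \eqref{eq:main}. Since $F_1'>0$, any affine normalization with error $O(N^{-2/3})$ differs from $\widehat\lambda$ by a shift and a relative dilation of size $O(N^{-2/3})$. On $[0,1]$, it therefore changes \eqref{eq:main} by a combination of $F_1'$ and $sF_1'$, up to $O(N^{-5/6})$. The functions $F_1'$, $sF_1'$, $s^2F_1'$, $F_1''$ are linearly independent there. Otherwise, by analyticity, $\log F_1'$ would be a polynomial of degree at most three, and $F_1$ would be Gaussian. The lower bound follows.
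\end{proof}

\section{Proof of Proposition \ref{prop:diag}}\label{sec:diag}

In the first two subsections there are no open edges. We allow a diagram to carry \emph{scalar factors} of the form $z_e-\lambda_+$ or $1/N$. An active vertex is \emph{clean} if all its edges are rigid. It is \emph{branching} if it is clean and adjacent to at least two other active vertices. Let $n_p$ be the total degree of the passive vertices, $n_b$ the total degree of the branching vertices, and $n_s$ the number of scalar factors.

\subsection{A bound for a single diagram.}
\begin{lemma}\label{lem:size}
Let $v_0$ be the number of active vertices that are neither clean nor joined to another active vertex by a rigid edge. Then
\[
\val\Gamma\prec N^{v_0/3-n_p/6-2n_s/3-n_b/60}.
\]
\end{lemma}

\begin{proof}
Condition on $H$ and on the passive variables, and use \eqref{eq:ld} and \eqref{eq:B}. An edge with two passive ends is $O_\prec(N^{-1/3})$. An edge from an active vertex $a$ to a passive one equals $N^{-1/6}w^Tx_a$, with $|w|\prec N^{1/3}$ if it is soft and $|w|\prec N^{1/6}$ if it is rigid. This extracts the factor $N^{-n_p/6}$.

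Factor the matrix of each edge between distinct active vertices as $W_1^TW_2$, giving each factor the square roots of the singular values. Every half-edge $e$ at an active vertex that is not part of a loop now carries a linear map $W_e$, possibly of the form $w^T$. The matrix $\Omega_e=W_e^*W_e$ satisfies $\Tr\Omega_e^{3/2}\prec N$ and $\|\Omega_e\|_\HS\prec N^{2/3}$. For rigid edges, $\|\Omega_e\|_\HS\prec N^{1/2}$. Define the tensor
\[
\mathsf T_a=N\int(\text{loops at }a)\bigotimes_eW_ex\ (\mu_a-\mu_0)(\dd x).
\]
What remains is a contraction of these tensors along a graph without loops. By Cauchy--Schwarz it is at most $\prod_a\|\mathsf T_a\|_\HS$. Write $\|\mathsf T_a\|_\HS^2$ as a double integral of the loops times $\prod_ex'^T\Omega_ex$. H\"older's inequality gives
\begin{equation}\label{eq:T}
\|\mathsf T_a\|_\HS\prec N^{1-\deg a/6},\qquad\text{and}\qquad\|\mathsf T_a\|_\HS\prec N^{1-\deg a/4}\ \text{ if $a$ is clean}.
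\end{equation}
This suffices for degree at least six, where $1-\deg a/4\le-\deg a/12$.

Let $\deg a=4$, so that $\mathsf T_a$ is a contraction of $N^{-1}\cK_x$. Suppose that $a$ has a rigid edge to another active vertex. Then one $W_e$ has bounded operator norm, and we claim that $\|\mathsf T_a\|_\HS\prec1$. If $a$ has a loop, \eqref{eq:K} gives the bound $N^{-1}N^{2/3}N^{1/3}$. Otherwise we argue as in \cite[Section~4]{CL}. Diagonalize the other three $\Omega_e$, with eigenvalues $b_i,b_j',b_k''$ and eigenvectors $e_i,e_j',e_k''$, and put $\rho_{ijk}=|\cK_x[\cdot,e_i,e_j',e_k'']|^2$. By \eqref{eq:K}, the sum of $\rho_{ijk}$ over any one index is $O(1)$. Hence
\[
N^2\|\mathsf T_a\|_\HS^2\lesssim\sum b_ib_j'b_k''\rho_{ijk}\le\sum\bigl[(b_ib_j')^{3/2}+(b_ib_k'')^{3/2}+(b_j'b_k'')^{3/2}\bigr]\rho_{ijk}\prec N^2.
\]

Finally, let $a$ be branching of degree four, and let $b\ne a$ be an active neighbor. View $\mathsf T_a$ as a map from the indices shared with $b$ to its other indices. If all four half-edges lead to other active vertices, \eqref{eq:K} shows that this map has norm $O(N^{-1/2})$. If $a$ has a loop, then $\|\mathsf T_a\|_\HS\lesssim N^{-1/2}$. If it has a passive neighbor, then $\|\mathsf T_a\|_\HS\prec N^{-1/3}$. So contracting $\mathsf T_a$ into $\mathsf T_b$ always gains $N^{-1/3}$. Do this for an independent set containing at least a fifth of these vertices. No loops are created, and the gain is at least $N^{-1/15}=N^{-4/60}$ per branching vertex of degree four.
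\end{proof}

This also proves Proposition~\ref{prop:diag}(a). In that case all bounds are deterministic and hold with $\lesssim$. A factor $N^{-1/2}$ is gained from a vertex of degree at least six, or from a vertex of degree four with exactly one loop or with two distinct neighbors.

\subsection{The self-consistent expansion.}
A \emph{marked} edge carries $x_a^TJx_b$. It is the difference of a soft edge at $z_e=z$ and at $z_e=\bar z$, divided by $2\ii$.

\begin{lemma}\label{lem:exp}
Let $\Gamma$ have $v$ vertices, all active, $q$ components and $m$ marked edges. Then
\[
\E\val\Gamma\prec\min\{N^{-m/3},\,N^{-(v-2q)/120}\}.
\]
\end{lemma}

\begin{proof}
Give each soft or marked edge its own label $z_e$. The procedure below does not depend on the values of the labels.

\emph{One step.} Order the active vertices by age. Take the oldest one $a$ that is not clean, and a soft edge $x_a^TAB(z_e)A'x_b$ at $a$. If $\mathbb T$ is the set of removed columns, then
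\begin{equation}\label{eq:sce}
B(z_e)=\Pi\Bigl[(z_e-\lambda_+)+\frac{|\mathbb T|}{Nd}\Sigma-\sum_{\ell\notin\mathbb T}\Bigl(x_\ell x_\ell^T-\frac\Sigma{Nd}\Bigr)\Bigr]R(z_e).
\end{equation}
After writing $R=\Pi+B$, the first two terms give diagrams with a new scalar factor. Whenever a factor $x_a^TA''x_a$ appears, we split it into a rigid loop and a bounded constant.

In the summand $\ell$, let primes denote removal of column $\ell$. Substitute
\[
x_\ell^TR=\frac{x_\ell^TR'}{d+\zeta},\qquad R=R'-\frac{R'x_\ell x_\ell^TR'}{d+\zeta},\qquad\zeta=x_\ell^TB'x_\ell+(x_\ell^T\Pi x_\ell-N^{-1}\Tr\Sigma\Pi),
\]
using the first identity for the factor $x_\ell^TR$ in \eqref{eq:sce} and the second in all other resolvents. We have $\zeta\prec N^{-1/3}$, and deterministically $|d+\zeta|^{-1}\le|z|/\eta$. So we may expand the denominators to a finite order, with error $O(N^{-D})$. The two terms of order zero cancel, because $\E x_\ell x_\ell^T=\Sigma/N$. Writing $R'=\Pi+B'$, the other terms are diagrams with a new vertex $\ell$.

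In the terms coming from $\Sigma/(Nd)$, the sum over $\ell$ is an average, and $\ell$ is passive of degree at least two. In the terms coming from $x_\ell x_\ell^T$, the vertex $\ell$ has degree at least four and the rigid edge $x_a^TA\Pi x_\ell$. Here we write $\sum_\ell\mu_\ell=N^{-1}\sum_\ell(N\Delta_\ell+N\mu_0)$. The first part makes $\ell$ active. We call this an \emph{active step}, and $a$ the \emph{parent} of $\ell$. In the second part we use Gaussian integration by parts,
\[
N\int(x_a^TA\Pi x)F(x)\,\mu_0(\dd x)=\int x_a^TA\Pi\Sigma\nabla F(x)\,\mu_0(\dd x).
\]
This moves one further half-edge from $\ell$ to $a$, and leaves a passive vertex of degree at least two.

A step thus gives a bounded combination of diagrams, averaged over $\ell$. The coefficients and deterministic matrices do not depend on the labels. The construction has the following properties.
\begin{enumerate}
\item[(1)] Existing rigid edges, scalar factors and degrees of passive vertices are unchanged. The number of soft half-edges at an existing active vertex does not increase.
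\item[(2)] An active step decreases this number at the parent. Every other step increases $n_p+n_s$.
\item[(3)] The number of components of the graph induced on the active vertices increases by at most the increase of $n_p$. Indeed, an active step only reroutes edges through $\ell$, while a new passive vertex of degree $2i$ removes at most $i+1$ old edges.
\end{enumerate}

\emph{Termination.} We stop when all active vertices are clean, and then call the diagram \emph{terminal}. We also stop when the bound of Lemma~\ref{lem:size} is below $N^{-D}$. Note that $v_0\le v$ throughout. Along an infinite sequence of steps $n_p+n_s$ would stay bounded, so eventually all steps would be active. By (1) and (2), each active vertex would eventually become clean, and infinitely many new vertices would be parents. A clean new vertex that is a parent is branching. Hence $n_b\to\infty$, contradicting the stopping rule. Each step produces finitely many graphs, so by K\"onig's lemma the procedure ends after a number of steps independent of $N$.

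\emph{Terminal diagrams.} Here $v_0=0$, and every soft edge has two passive ends. When we take the differences that define the marked edges, only the diagrams containing all $m$ of their labels survive. Each label then occurs on a soft edge or in a scalar factor, so $n_p/2+n_s\ge m$. Lemma~\ref{lem:size} gives $N^{-m/3}$.

By (3), the graph on the active vertices has at most $q+n_p$ components. In a component with at least three vertices, each vertex is branching or adjacent to a branching vertex. Therefore $v\le2(q+n_p)+2n_b$, and Lemma~\ref{lem:size} gives the second bound.
\end{proof}

\subsection{Open edges.}
\begin{proof}[Proof of Proposition \ref{prop:diag}(b)]
We have $\val\Gamma=\langle\bigotimes_e\Xi_e,\mathsf Z\rangle$ for a tensor $\mathsf Z$ with $2m$ legs of the form $Rx_a$. So $|\val\Gamma|\le\eta^m\|\mathsf Z\|_\HS$. Delete the open edges, take a conjugate copy of the remaining diagram, and join each free half-edge to its copy by a marked edge. Since $J=\eta R\bar R$, the new diagram has value $\eta^{2m}\|\mathsf Z\|_\HS^2$. It has $2v$ vertices and $2m$ marked edges. If each component of $\Gamma$ contains an open edge, it has at most $2m$ components.

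Apply Lemma~\ref{lem:exp} to disjoint unions of arbitrarily many copies, and use Markov's inequality. This bounds $\eta^m\|\mathsf Z\|_\HS$ by $O_\prec(N^{-m/3})$ and, in the second case, by $O_\prec(N^{-(v-2m)/120})$. Finally, $\max\{m/3,(v-2m)/120\}\ge v/126$.
\end{proof}

\section{Proof of Proposition \ref{prop:smooth}}\label{sec:smooth}

Put $D'=D+2$ and $L=\lceil10D'/\delta\rceil$. Choose $\eps_2$, then $\eps_1$, then $\eps$, each sufficiently small in terms of $L$ and the preceding ones. Constants may depend on $L$. Let
\[
n=\lceil N^{2/3-2\delta}\rceil,\qquad K_1=\lceil N^{\eps_1}\rceil,\qquad K_2=\lceil N^{\eps_2}\rceil.
\]

\subsection{Construction of $U$.}
Write $H=H'+\sum_{\ell\le n}x_\ell x_\ell^T$. Put $t=n/(Nd)$, $\mathsf L=(I-t\Sigma/E)^{1/2}$ and $\widetilde H=\mathsf L^{-1}H'\mathsf L^{-1}$. Then
\[
H'+t\Sigma-E=\mathsf L(\widetilde H-E)\mathsf L.
\]
The matrix $\widetilde H$ is again a sample covariance matrix. Since $t/E=-m_+n/N+O(1/N)$, its function $f$ is, up to $O(1/N)$,
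\[
\widetilde f(m)=-\frac1m+\frac1N\sum_\alpha\frac{\sigma_\alpha}{1+\sigma_\alpha\{m-(m-m_+)n/N\}}.
\]
We have $\widetilde f(m_+)=\lambda_+$ and $\widetilde f'(m_+)=O(n/N)$. So $\widetilde H$ satisfies our assumptions with $\tau/2$, its edge is $\lambda_++O(\eta)$, and its matrix $\Pi$ differs from ours by $O(n/N)$.

Let $O_j$ be the matrix of its top $j$ eigenvectors, and set $U=\mathsf LO_K$. For $0\le j\le n$ define
\[
G_j=\Bigl(H'+\sum_{\ell\le j}x_\ell x_\ell^T+\frac{n-j}{Nd}\Sigma-E-\kappa UU^T\Bigr)^{-1},
\]
so that $G_n=G$. We truncate $G_0$ to
\[
G_*=-N^{2/3}\Phi\sg\Phi^T,\qquad\Phi=\mathsf L^{-1}O_{K_2},\qquad\sg=\diag\Bigl(\frac\eta{E-\lambda_j(\widetilde H)+\kappa\mathbf 1_{j\le K}}\Bigr)_{j\le K_2}.
\]
By rigidity, with overwhelming probability,
\[
G_0<0,\quad\|G_0\|_\HS\lesssim N^{2/3},\quad\|G_0-G_*\|_\HS\lesssim N^{2/3-\eps_2/6},\quad0<\sg\le1,\quad\sg_j\ge K_1^{-1}\ \ (j\le LK_1).
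\]
Lemma~\ref{lem:def}(b) for $\widetilde H$ gives $1+N^{-1}\Tr\Sigma G_0=d+O_\prec(N^{-1/3+C\eps})$.

Stop the process when $\|G_j-G_0\|_\HS+|\Tr\Sigma(G_j-G_0)|$ exceeds $N^{2/3}$. Before that time, \eqref{eq:ld} and the Sherman--Morrison formula show that negative definiteness persists and that, in trace norm,
\[
G_{j+1}-G_j=-d^{-1}G_j(x_{j+1}x_{j+1}^T-\Sigma/N)G_j+O_\prec(N^{C\eps}).
\]
The main term is a martingale difference of trace norm $O_\prec(N^{1/3})$. Burkholder's inequality bounds the stopped quantity by $O_\prec(\sqrt nN^{1/3}+nN^{C\eps})$. So with overwhelming probability the process is never stopped, $G<0$, and $\|G-G_0\|_\HS\prec N^{2/3-\delta}$. The same holds for the matrix $G^{(I)}$ obtained by omitting a bounded set $I$ of the $n$ columns. By Lemma~\ref{lem:def}(c),
\begin{equation}\label{eq:close}
\|G^{(I)}_\cV-G_*\|_\HS\prec N^{2/3-\eps_2/6},\qquad1+N^{-1}\Tr\Sigma G_\cV^{(I)}-d\prec N^{-1/3+C\eps}.
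\end{equation}
Put $S=\kappa U^TG_\cV U$. When $G_\cV<0$, we have
\begin{equation}\label{eq:cone}
H+\cV\le E\iff G_\cV^{-1}+\kappa UU^T\le0\iff S\ge-I.
\end{equation}
We redefine $S=0$ on the negligible event where it is undefined or $\|S\|_\HS>N$.

\subsection{Reduction to a polynomial in random signs.}
For $\ell\le n$, take independent copies $x_\ell^\pm$ and a uniform sign $\omega_\ell$, and realize the column as $x_\ell^{\omega_\ell}$. Let $\nabla_I$ be the product of the half-differences in $\omega_\ell$, $\ell\in I$. Put $D_\ell=\frac12(x_\ell^+x_\ell^{+T}-x_\ell^-x_\ell^{-T})$ and
\[
\mathcal M(D_1,\ldots,D_m)=\kappa(-d)^{-m}\sum_\pi U^TG_*D_{\pi(1)}G_*\cdots D_{\pi(m)}G_*U,
\]
where $\pi$ runs over permutations.

Expand $G_\cV$ around $G_\cV^{(I)}$, as in the proof of Lemma~\ref{lem:rem}. The terms are walks on $I$, and a walk with $i$ visits contributes $O_\prec(N^{-i/3+C\eps})$ to $S$. The operator $\nabla_I$ retains only the walks that visit all of $I$. The shortest of them are the permutations. By \eqref{eq:ld} and \eqref{eq:close}, for $1\le|I|\le L$,
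\begin{equation}\label{eq:walsh}
\nabla_IS\prec N^{-|I|/3+C\eps},\qquad\nabla_IS-\mathcal M\bigl((D_\ell)_{\ell\in I}\bigr)\prec N^{-|I|/3-\eps_2/6+C\eps}.
\end{equation}
By Fubini's theorem, these bounds also hold in $L^2(\omega)$ with overwhelming probability in $(H',x^\pm)$. They then apply to the Walsh coefficients $\E_\omega\nabla_IS$. Let $S_L$ be the part of $S$ of degree less than $L$ in $\omega$. Then
\begin{equation}\label{eq:trunc}
\E_\omega\|S-S_L\|_\HS^2\le\sum_{|I|=L}\E_\omega\|\nabla_IS\|_\HS^2\le N^{-\delta L}.
\end{equation}

We also need nondegeneracy. Put $\widetilde D_\ell=N\Phi^TD_\ell\Phi$. Its entries are $O_\prec(1)$. For symmetric $Z$,
\[
\E\bigl[(\Tr Z\widetilde D_\ell)^2\mid H'\bigr]=\Tr(Z\Phi^T\Sigma\Phi)^2+\tfrac12\cK_{x_\ell}[\Phi Z\Phi^T,\Phi Z\Phi^T].
\]
Rigidity for the population $I$ gives $H'\le C\Sigma$, so $\Phi^T\Sigma\Phi\gtrsim\Phi^TH'\Phi\ge c$. Next, $O_{K_2}ZO_{K_2}^T=\widetilde R\,\Xi\widetilde R$ with $\|\Xi\|_\HS\prec\eta^2K_2^{4/3}\|Z\|_\HS$, where $\widetilde R$ is the resolvent for $\widetilde H$. Apply Proposition~\ref{prop:diag}(b) to one vertex with two open loops. It bounds the cumulant term by $O_\prec(N^{-1}K_2^{8/3})\|Z\|_\HS^2$, simultaneously for all $Z$. Empirical covariances of $\nu$ of the $\widetilde D_\ell$ deviate from their conditional means by $O_\prec(\nu^{-1/2})$ entrywise. So, with overwhelming probability,
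\begin{equation}\label{eq:nondeg}
\frac1\nu\sum_{\ell\in I}(\Tr Z\widetilde D_\ell)^2\ge c\|Z\|_\HS^2
\end{equation}
for all symmetric $Z$ and all intervals $I\subset\{1,\ldots,n\}$ of length $\nu\ge N^{1/3}$.

We now fix $(H',x^\pm)$ in the event where all these estimates hold.

\subsection{The characteristic function.}
\begin{lemma}\label{lem:cf}
If $\Theta$ is symmetric and $N^{3\delta}\le\|\Theta\|_\HS\le N^{D'+1}$, then
\[
|\E_\omega e^{\ii\Tr\Theta S_L}|\le\exp(-cN^{\eps_1/2}).
\]
\end{lemma}

\begin{proof}
\emph{Decoupling.} The intervals $[N^{1.1m\delta},N^{m/6}]$, $m\ge2$, overlap. So we can choose $2\le m<L$ and an integer $N^{1/3}\le\nu\le n/m$ such that
\[
\|\Theta\|_\HS\,\varrho^m\asymp N^{\eps_2/20},\qquad\varrho=\sqrt\nu N^{-1/3}.
\]
Take disjoint intervals $I_1,\ldots,I_m$ of length $\nu$, and independent copies $\omega_\ell'$ of their signs. Let $\psi$ be the $m$-fold difference of $\Tr\Theta S_L$, where the $i$th difference replaces $\omega$ by $\omega'$ on $I_i$. Applying Cauchy--Schwarz $m$ times gives
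\[
|\E e^{\ii\Tr\Theta S_L}|^{2^m}\le\E e^{\ii\psi}.
\]
Only monomials meeting every $I_i$ contribute to $\psi$. Since $U^T\Phi=(I_K,0)$, \eqref{eq:walsh} yields
\[
\psi=\Lambda(W_1,\ldots,W_m)+g,\qquad W_i=\nu^{-1/2}\sum_{\ell\in I_i}(\omega_\ell-\omega_\ell')\widetilde D_\ell,
\]
where, with $\Theta$ extended by zero,
\[
\Lambda(W_1,\ldots,W_m)=-N^{2\eps}(\varrho/d)^m\sum_\pi\Tr\bigl[\Theta\sg W_{\pi(1)}\sg\cdots W_{\pi(m)}\sg\bigr].
\]
The polynomial $g$ has degree less than $L$, and
\[
\|g\|_2\le N^{\eps_2/20+C\eps}(N^{-\eps_2/6}+N^{-\delta})\le N^{-\eps_2/10}.
\]

\emph{Removing $g$.} Let $p=\lceil N^{\eps_1/2}\rceil$. Hypercontractivity \cite[Chapter~9]{OD} gives
\[
\|g\|_{2p}\le(2p)^{L/2}\|g\|_2\le1/2.
\]
Write $\Lambda(W_1,\ldots,W_m)=\sum_{\ell\in I_m}a_\ell(\omega_\ell-\omega_\ell')$, and use $e^{\ii a\omega}=\cos a+\ii\omega\sin a$. As a function of the signs of $I_m$, the part of $e^{\ii\Lambda}$ of degree at most $pL$ has squared $L^2$ norm at most $2^{pL}\prod_\ell(1-\frac12\sin^2a_\ell)^2$. Expanding $e^{\ii g}$ to order $p$ and using Cauchy--Schwarz, we get
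\begin{equation}\label{eq:g}
|\E e^{\ii\psi}|\lesssim2^{-p}+\Bigl(2^{pL}\,\E\exp\Bigl(-\sum_\ell\sin^2a_\ell\Bigr)\Bigr)^{1/2}.
\end{equation}
It remains to bound the last expectation by $e^{-cK_1}$.

\emph{Gaussian replacement.} Let $\Gamma_i$ be independent centered Gaussian symmetric $K_2\times K_2$ matrices, with covariance a small constant times the identity for the Hilbert--Schmidt product. Outside an event of probability $O(e^{-K_2})$, all $W_i$ and $\Gamma_i$ have norm at most $K_2^3$, by Hoeffding's inequality. Inserting $m-1$ of them into $\Lambda$ then leaves a linear form of norm at most $N^{1/8}$. In particular $|a_\ell|\le1$. By \eqref{eq:nondeg}, up to $O(e^{-K_2})$,
\[
\E\exp\Bigl(-\sum\sin^2a_\ell\Bigr)\le\E e^{-c\|\Lambda(W_1,\ldots,W_{m-1},\cdot)\|_\HS^2}=\E e^{\ii\Lambda(W_1,\ldots,W_{m-1},\Gamma_m)}.
\]
For $\|Z\|_\HS\le N^{1/8}$, \eqref{eq:nondeg} also gives
\[
\E e^{\ii\Tr ZW_i}=\prod_{\ell\in I_i}\cos^2(\nu^{-1/2}\Tr Z\widetilde D_\ell)\le e^{-c\|Z\|_\HS^2}=\E e^{\ii\Tr Z\Gamma_i}.
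\]
Replacing the $W_i$ one at a time, we obtain the upper bound $\E e^{\ii\Lambda(\Gamma_1,\ldots,\Gamma_m)}+O(e^{-K_2})$.

\emph{The Gaussian form.} Integration over $\Gamma_i$ produces $e^{-c\|Z\|_\HS^2}$, where $Z$ represents the remaining linear form. Hence replacing any $\Gamma_i$ by its projection onto a subspace can only increase $\E e^{\ii\Lambda}$.

Let $w\in\R^K$ be a unit eigenvector of $\sg\Theta\sg$ whose eigenvalue has largest modulus. Then $|w^T\sg\Theta\sg w|\ge K_1^{-3}\|\Theta\|_\HS$. Choose distinct basis vectors $e_{i,j}$, for $1\le i<m$ and $j\le K_1$, with indices in $(K,mK_1]$. Put $e_{0,j}=e_{m,j}=w$. Project $\Gamma_i$ onto the span of the matrices $e_{i-1,j}e_{i,j}^T+e_{i,j}e_{i-1,j}^T$, $j\le K_1$, and call its coordinates $\xi_{i,j}$. A nonzero product in $\Lambda$ must start and end at $w$. So only the identity permutation and its reversal contribute, and
\[
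\Lambda=\sum_{j\le K_1}b_j\,\xi_{1,j}\cdots\xi_{m,j},\qquad|b_j|\gtrsim N^{\eps_2/20}K_1^{-m-2}\ge1.
\]
The summands are independent, and each has characteristic function at most $1-c$ at the point $1$. This gives the bound $e^{-cK_1}$, and \eqref{eq:g} proves the lemma.
\end{proof}

\subsection{Conclusion.}
Let $\mathsf d=K(K+1)/2$. Let $\rho$ be the density of $S'=S_L+N^{-D'}\Gamma$, where $\Gamma$ is an independent standard Gaussian vector in the $\mathsf d$-dimensional space of symmetric matrices. By Lemma~\ref{lem:cf} and the Gaussian factor, the integral of $|\widehat\rho|$ over $\|\Theta\|_\HS\ge N^{3\delta}$ is at most $\exp(-N^{\eps_1/3})$.

Multiply $\widehat\rho$ by a smooth cutoff in each coordinate, equal to $1$ on $[-N^{3\delta},N^{3\delta}]$ and to $0$ outside twice this interval. Let $\rho_0$ be the inverse transform. Then $\|\rho-\rho_0\|_{L^\infty}\le\exp(-N^{\eps_1/3})$, and the first absolute moments of $\rho$ and $|\rho_0|$ are at most $C^{\mathsf d}N^2$. Splitting at radius $\exp(\mathsf d^2)$ shows that $\|\rho-\rho_0\|_{L^1}$ is negligible.

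Let $\mathcal H$ be convolution with the law of $N^{-4\delta}\Gamma$. By Bernstein's inequality in each coordinate, $1-\mathcal H$ has $L^1$ operator norm at most $2\mathsf dN^{-2\delta}\le N^{-\delta}$ on functions with the Fourier support of $\rho_0$. Hence $\|(1-\mathcal H)^L\rho\|_{L^1}\lesssim N^{-D}$. Define
\[
\varphi=\bigl(1-(1-\mathcal H)^L\bigr)\mathbf 1_{\{\,\cdot\,\ge-I\}}.
\]
This function has the required derivative bounds, and for every real $b$,
\[
\Prob(S'+b\ge-I)=\E\varphi(S'+b)+O(N^{-D}).
\]
By \eqref{eq:trunc}, $\|S-S'\|_\HS\le N^{1-D'}$ outside an event of probability $O(N^{-D})$. Take $b=\pm N^{1-D'}$ and use the Lipschitz bound for $\varphi$. This gives $\Prob(S\ge-I)=\E\varphi(S)+O(N^{-D})$. Averaging over $(H',x^\pm)$ and using \eqref{eq:cone} proves Proposition~\ref{prop:smooth}. \qed

\section{Proof of Proposition \ref{prop:gauss}}\label{sec:gauss}

By rotation invariance, $V=V_n$ is a symmetric function of the eigenvalues $r_1,\ldots,r_M$ of its argument. We consider it for $E\asymp1$ on the set
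\begin{equation}\label{eq:dom}
cN^{-D_0}\le r_\alpha\le C,\qquad\Bigl|\sum r_\alpha^2-N\Bigr|\le C.
\end{equation}
The corresponding populations $\sigma_\alpha=r_\alpha/(1+r_\alpha)$ satisfy Assumption~\ref{ass:S} for some $\tau$, with $m_+=-1+O(1/N)$.

\subsection{Dependence on the population.}
\begin{lemma}\label{lem:dV}
On \eqref{eq:dom}, all partial derivatives of $V$ in $r$ of order $j$ are $O_\prec(N^{-j/3})$. For $j\ge1$ and each $\eps>0$, they are negligible when $|E-\lambda_+|\ge N^{-2/3+\eps}$.
\end{lemma}

\begin{proof}
Fix a bounded set $I$ of coordinates, and let $H$ be the Gaussian matrix with $r_\alpha=1$ on $I$. Other values of $r_I$ correspond to the event $H+\cV\le E$ with $\cV=\frac E2\diag(1-1/r_\alpha)_{\alpha\in I}$. For $E$ as in \eqref{eq:window}, this perturbation satisfies \eqref{eq:V}, and
\[
\cV(1+G\cV)^{-1}=T(1+ZT)^{-1},\qquad T=\tfrac E2\diag(r_\alpha-1)_{\alpha\in I},\qquad Z=G_{II}+2/E.
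\]
By Lemma~\ref{lem:def}(b), $Z\prec N^{-1/3+C\eps}$ and $\sqrt\kappa|Ge_\alpha|\prec N^{-1/6+C\eps}$. Apply Proposition~\ref{prop:smooth} and expand in $T$. Up to $O(N^{-D})$, the function $V$ is then a polynomial in $r_I-1$ whose coefficients of degree $j$ are $O(N^{-j/3+C\delta j})$. Outside \eqref{eq:window}, rigidity shows that $V$ differs negligibly from a constant.

Differentiating the Gaussian density bounds each derivative of $V$ by a fixed power of $N$. So the Landau--Kolmogorov inequality transfers both approximations to the derivatives. Since $D$ and $\delta$ are arbitrary, the lemma follows.
\end{proof}

Fix $r$, a large $L$, and a bounded set $I$ of more than $L$ coordinates. The Taylor polynomial of $V$ of degree less than $L$ in these coordinates, at $(1,\ldots,1)$, is symmetric. At a point $r'$ that agrees with $r$ outside $I$, it is therefore a polynomial $\cQ_r(t)$ in
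\[
t_m=\sum_\alpha(r_\alpha'^m-r_\alpha^m),\qquad m<L.
\]
Give $t_m$ weight $m$. By Lemma~\ref{lem:dV}, the coefficients of weight $w$ are $O_\prec(N^{-w/3})$, and $V(r')=\cQ_r(t)+O_\prec(N^{-L/3})$ in $C^2$ norm.

As $r_I'$ varies, $t$ fills a set containing a ball of fixed radius. So this approximation determines the coefficients up to $O_\prec(N^{-L/3})$. Comparing two choices of $I$ with their union shows that, to this accuracy, $\cQ_r$ does not depend on $I$. Likewise $\cQ_{r'}=\cQ_r(\,\cdot+t)$ when $r'$ differs from $r$ in one coordinate. Changing the coordinates one at a time, we obtain
\begin{equation}\label{eq:Q}
V(r')=\cQ_r(t)+O_\prec(N^{1-L/3})\qquad\text{whenever }\sum_\alpha|r_\alpha'-r_\alpha|\le C.
\end{equation}

\subsection{The differential equations.}
Put $\phi_\alpha=r_\alpha(1+r_\alpha)\partial_{r_\alpha}V$. Homogeneity gives $E\partial_EV=-\sum_\alpha\phi_\alpha$. In our variables, Muirhead's equations read
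\begin{equation}\label{eq:pde}
2r_\alpha\partial_{r_\alpha}\phi_\alpha-\{NE(1+r_\alpha)-nr_\alpha\}\partial_{r_\alpha}V+\sum_{\beta\ne\alpha}r_\beta\frac{\phi_\alpha-\phi_\beta}{r_\alpha-r_\beta}=0.
\end{equation}
Appendix~\ref{app:pde} derives them for all $M$ and $n$.

For $\mathbf k=(k_1,\ldots,k_i)$, write $g_{\mathbf k}=\prod_j(k_j\partial_{t_{k_j}})\cQ_r$ and $|\mathbf k|=\sum k_j$. Put
\[
g_0=g_{-1}=0,\qquad w_m=\sum_{k,l\ge1,\ k+l=m}g_{kl},\qquad p_j=\sum_\alpha r_\alpha^j+t_j.
\]
At $r'$ we have $\partial_{r_\beta}V\simeq\sum_kg_kr_\beta'^{\,k-1}$ for every $\beta$. This may also be used in the difference quotients of \eqref{eq:pde}, because the Taylor remainder for $I\cup\{\beta\}$ is symmetric and small in $C^2$. For $\alpha\in I$, equation \eqref{eq:pde} becomes $\sum_{m\le L}\mathcal L_m(t)r_\alpha'^m\simeq0$, where
\begin{equation}\label{eq:L}
\begin{aligned}
\mathcal L_m={}&\sum_{j\ge2}(p_j+p_{j+1})g_{m+j}-(NE-n-p_1)g_m-(NE-p_1-p_2)g_{m+1}\\
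&+m(g_m+g_{m-1})+2(w_m+w_{m-1}).
\end{aligned}
\end{equation}
When the $r_\alpha'$, $\alpha\in I$, are separated from each other, inverting a Vandermonde matrix gives $\mathcal L_m(t)\simeq0$. Such $t$ fill a ball of fixed radius, so $\mathcal L_m\simeq0$ coefficientwise.

The case $m=0$ says that $\sum_\alpha\phi_\alpha\simeq NEg_1$. Hence $\partial_E\cQ_r\simeq-N\partial_{t_1}\cQ_r$. From now on, let $r$ be the spectrum of $P$, and evaluate the $g_{\mathbf k}$ at $t=0$. Since $\partial_E=Nh\partial_s$, iteration gives
\begin{equation}\label{eq:g1}
g_{1\cdots1}\simeq\partial^{\,i}\sF_n\qquad(i\text{ indices}).
\end{equation}
Put $\widehat g_{\mathbf k}=N^{|\mathbf k|/3}g_{\mathbf k}$. Lemma~\ref{lem:dV} gives $s^j\widehat g_{\mathbf k}\prec1$ for every $j$. In particular $\cD\sF_n\prec1$.

We claim that, for every nonempty $\mathbf k$,
\begin{equation}\label{eq:all}
\widehat g_{\mathbf k}\simeq\cD\sF_n.
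\end{equation}
Apply $\prod_j(k_j\partial_{t_{k_j}})$ to $\mathcal L_m\simeq0$ at $t=0$, and multiply by $N^{w/3-1}$, where $w=|\mathbf k|+m+2$. The two brackets in \eqref{eq:L} that contain $E$ equal $u+O(1)$. The result expresses $c_2\widehat g_{\mathbf k,m+2}$ through two kinds of terms:
\begin{itemize}
\item quantities $\widehat g$ of weight less than $w$, with bounded polynomial coefficients in $s$;
\item the terms $c_jN^{-(j-2)/3}\widehat g_{\mathbf k,m+j}$ with $j\ge3$.
\end{itemize}
Each substitution thus lowers the weight or gains $N^{-1/3}$. To any given accuracy, finitely many substitutions leave only the derivatives \eqref{eq:g1}. This proves \eqref{eq:all}.

The relation $\mathcal L_0\simeq0$ now gives the better estimate $g_2\simeq N^{-1}\cD\sF_n$. Under the hypotheses of Proposition~\ref{prop:gauss}(a), the ordered eigenvalues of $P'$ and $P$ have $\ell^1$ distance $t_1\le C$. So \eqref{eq:Q}, \eqref{eq:g1} and \eqref{eq:all} prove part (a).

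\subsection{Deformation to the limit.}
Let $n=N$ and $\sF=\sF_N$. Move $r$ along a path with $\sum r_\alpha^2=N$ and $|\dot r_\alpha|\le C$, keeping $s$ fixed. Then
\[
\dot\sF\simeq-\dot ug_1+\sum_{k\ge3}\frac{\dot p_k}kg_k.
\]
With $\ell=\dot c_2/c_2$, we have
\begin{gather*}
\dot u=\frac{(u-\fm_0)\ell}3-\frac{\dot\chi_3}2,\qquad\frac{\dot p_3}{Nc_2}=\ell,\qquad\frac{\dot p_4}{Nc_2}=\dot\chi_3+(\chi_3-1)\ell,\\
\frac{\dot p_5}{Nc_2}=\dot\chi_4-\dot\chi_3+(\chi_4-\chi_3+1)\ell.
\end{gather*}
Put $\varpi=-h^2s^2\sF'$, and compute modulo terms $N^{-1}\cD\sF$. The relations $\mathcal L_1\simeq0$ and $\mathcal L_0\simeq0$ give $ug_3=\varpi$ and $ug_2=(1-\chi_3)\varpi$. Then $\mathcal L_3$, $\mathcal L_2$ and $\mathcal L_1$ give, in turn,
\begin{align*}
Nc_2g_5&=\varpi-2g_{11},\\
Nc_2g_4&=-2g_1+2(1-\chi_3)(\varpi-g_{11}),\\
Nc_2g_3&=(u-1+2\chi_3)g_1+(1-\chi_3)\varpi-2\chi_3(1-\chi_3)(\varpi-g_{11})-\chi_4(\varpi-2g_{11}).
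\end{align*}
The terms with $k\ge6$ are of type $N^{-1}\cD\sF$. Substitute these formulas and use \eqref{eq:ab}. The coefficient of $g_1$ vanishes. The coefficients of $\varpi$ and of $g_{11}\simeq h^2\sF''$ are $\dot\fa-\frac23\ell\fa$ and $\dot\fb-\frac23\ell\fb$, respectively. Since the derivative of $h^2$ is $-\frac23\ell h^2$, this says that
\begin{equation}\label{eq:flow}
\dot\sF\simeq(\dot\cA+N^{-1}\cD)\sF.
\end{equation}

Any two populations with the same $N$ are joined by such a path: interpolate $r$ linearly and normalize. If their dimensions differ, first pad the shorter vector with entries $N^{-D_0}$, which has an effect $O(N^{-D})$ for large $D_0$. For white Wishart matrices, $\sF$ and $\cA$ are unchanged when $M$ and $N$ are exchanged, by the formulas of Remark~\ref{rem:white}. We can therefore pass from $\Sigma$ to the white model of size $(N,N)$, then to $(2N,N)$, which is the same as $(N,2N)$, then to $(2N,2N)$, and so on.

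Parametrize the concatenated path by $\theta\in[0,\infty)$. The sample size $N_\theta$ grows geometrically, $\cA_\theta\to0$, and $\sF_\theta\to F_1$ by Johnstone's theorem \cite{Joh}. The errors in \eqref{eq:flow} are summable, so
\[
\sF_\theta=F_1-\int_\theta^\infty(\dot\cA_{\theta'}+N_{\theta'}^{-1}\cD_{\theta'})\sF_{\theta'}\,\dd\theta'+O(N_\theta^{-D}).
\]
Substitute this identity into itself. Each substitution gains $N^{-2/3}$, so finitely many suffice. The first iterate gives $\cA_0F_1+N^{-1}\cD F_1$, and the later ones are of the form $N^{-4/3}\cD F_1$. This proves part (b). \qed

\appendix

\section{Proof of Lemma \ref{lem:def}}\label{app:def}
Let $W=R^{-1}-G^{-1}=E-z+\kappa UU^T$. We have $G=R+RWR+RWGWR$ and $R^2=J/\eta+2\ii\eta R\bar RR$. This gives the first formula of (a), with
\[
\Xi=\kappa UU^T+WGW+2\ii\eta(E-z)\bar R.
\]
The second follows from $G=R(1+WG)=(1+GW)R$ and $\|WG\|_\op\prec N^{C\eps}$. Part (b) follows from these identities, Theorem~\ref{thm:ll}, and $|Ra|^2=a^*Ja/\eta\prec N^{1/3}$.

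For (c), put
\[
T=\cV(1+\Pi\cV)^{-1}=\Pi^{-1}\{\Pi-(\Pi^{-1}+\cV)^{-1}\}\Pi^{-1}.
\]
This matrix is deterministic, with bounded norm and rank, and
\[
G_\cV=G-GT\{1+(G-\Pi)T\}^{-1}G.
\]
By (b), the compression of $G-\Pi$ to the range of $\cV$ is small. So the inverse exists and the trace norm bound holds. The same applies to $\theta\cV$ for all $\theta\in[0,1]$, since \eqref{eq:V} is preserved along this segment. Hence $G^{-1}+\theta\cV$ stays invertible and keeps its signature. \qed

\section{Proof of \texorpdfstring{\eqref{eq:pde}}{the differential equations}}\label{app:pde}
Let $W=\sum_{\ell\le n}y_\ell y_\ell^T$ and $\mathsf V(A)=\Prob(W\le A)$, a smooth function of $A>0$. Let $\nabla_{ij}=\frac12(1+\delta_{ij})\partial_{A_{ij}}$. The indicator $\mathbf 1_+$ of the positive cone is invariant under congruences. Therefore $X\nabla\mathbf 1_+(X)=0$ as a distribution. Together with Gaussian integration by parts, this gives
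\[
A\nabla\mathsf V=\E\bigl[W\,\nabla\mathbf 1_+(A-W)\bigr]=\frac nN\nabla\mathsf V-\frac2N\nabla(A\nabla\mathsf V).
\]
At $A=\diag(a_\alpha)$, put $\phi_\alpha=-a_\alpha\partial_{a_\alpha}\mathsf V$. The diagonal entries of this identity are
\[
2\partial_{a_\alpha}\phi_\alpha+\Bigl(N-\frac n{a_\alpha}\Bigr)\phi_\alpha+\sum_{\beta\neq\alpha}\frac{\phi_\alpha-\phi_\beta}{a_\alpha-a_\beta}=0.
\]
The substitution $a_\alpha=E(1+1/r_\alpha)$ yields \eqref{eq:pde}. \qed

\end{document}
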